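\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{microtype}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{claim}[lemma]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\Oh}{\mathcal{O}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cut}{\operatorname{cut}}
\newcommand{\mincut}{\operatorname{mincut}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\cycle}{\mathcal{C}}
\newcommand{\one}{\mathbf{1}}

\title{An exponential lower bound for contraction-based\\ cut sparsifiers of any constant quality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A \emph{cut sparsifier} of quality $q$ replaces an edge-weighted graph with $k$ terminals
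by a smaller graph, changing the minimum cut of each bipartition of the terminals by a
factor of at most $q$. The standard way to build one is to merge vertices. It has been open
whether merging can achieve constant quality with polynomially many vertices.

We show that it cannot: for every constant $q \geq 2$ there are graphs on which quality $q$
requires $2^{k^{\Omega(1/(q^2\log q))}}$ vertices, even for convex combinations of
contractions. Moreover, quasipolynomial size forces quality
$\Omega(\sqrt{\log k}/\log\log k)$. The previous bound, by Chen, Tan, and Yang
[arXiv:2602.12645], reaches size $k^{1+o(1)}$ and concerns the more demanding flow
sparsifiers. We also give two side results. First, merging always achieves quality $q$ with
$2^{2^{\Oh(k \log q/q^2)}}$ vertices. Second, the $\Oh(k4^k)$ bound of Krauthgamer and
Rika [arXiv:1702.05951] for exact sparsifiers of planar graphs is optimal for edge
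contractions.
\end{abstract}

\section{Introduction}\label{sec:intro}

A large network often matters to an algorithm only through a few distinguished vertices.
One would then like to replace it, once and for all, by a network whose size depends only
on the number of these vertices. We study how small the replacement can be if it has to
retain the cut structure up to a constant factor.

Let $G$ be an undirected graph with nonnegative edge costs and a set $Q$ of $k$ terminals.
We write $\cut_G(A)$ for the total cost of the edges leaving $A \subseteq V(G)$. For
$S \subseteq Q$, a set $A$ with $A \cap Q = S$ is an \emph{$S$-separating cut}, and
$\mincut_G(S)$ is the least cost of such a cut. A graph $H$ with $Q \subseteq V(H)$ is a
\emph{cut sparsifier of quality $q$} if
\[
  \mincut_G(S) \leq \mincut_H(S) \leq q \cdot \mincut_G(S)
  \qquad \text{for all } S \subseteq Q.
\]
For $q=1$ it is called a \emph{mimicking network}. A \emph{contraction} of $G$ is obtained
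by partitioning $V(G)$ into parts, not necessarily connected, with at most one terminal
each, merging every part into one vertex, and adding up the costs of parallel edges.

Hagerup, Katajainen, Nishimura, and Ragde~\cite{HKNR} showed that every graph has a
contraction of quality $1$ with at most $2^{2^k}$ vertices. Karpov, Pilipczuk, and
Zych-Pawlewicz~\cite{KPZ} proved that contractions of quality $1$ do need doubly
exponential size. At the other extreme, $k$ vertices suffice for quality
$\Oh(\log k/\log\log k)$, by a convex combination of contractions~\cite{Moitra}, but no
sparsifier on $k$ vertices can guarantee quality
$o(\sqrt{\log k}/\log\log k)$~\cite{CLLM,MM}. The main question of the area is whether a
moderate number of additional vertices brings the quality down to a constant.
Chuzhoy~\cite{Chuzhoy} achieved this by contraction, with size polynomial in the total
capacity of the edges at the terminals. For weighted graphs, however, this capacity is not
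bounded in terms of $k$.

The known lower bounds leave room for contractions of constant quality and polynomial size.
Chen and Tan~\cite{CTcut} showed that contractions of quality $1+\eps$ need
$k^{\tilde\Omega(1/\eps)}$ vertices. For large constant quality, the closest result is a
recent one of Chen, Tan, and Yang~\cite{CTY} on \emph{flow} sparsifiers, which must
preserve all multicommodity flows and are in particular cut sparsifiers. They proved that
convex combinations of contractions with about $k\cdot 2^{(\log k)^{0.7}}$ vertices cannot
guarantee quality better than $(\log k)^{0.3}$.

\paragraph{Our results.}
We prove that every constant quality requires size exponential in a power of $k$, already
for cuts. The proof uses just one feature of contractions: their cuts can be pulled back to
the input graph.

\begin{definition}
Let $H$ be a graph with $Q \subseteq V(H)$. A \emph{lifting} for $H$ is a random map
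$\pi\colon V(G) \to V(H)$ that fixes every terminal and satisfies
\[
  \E\, \cut_G(\pi^{-1}(B)) \leq \cut_H(B) \qquad \text{for all } B \subseteq V(H).
\]
Its \emph{width} is the largest value that $|\pi(V(G))|$ takes with positive probability.
\end{definition}

Clearly, the width is at most $|V(H)|$. The quotient map of a contraction is a lifting. A
convex combination of contractions $H_i$ is formed by scaling each $H_i$ by a coefficient
$\lambda_i$ and gluing the graphs at the terminals. Choosing the $i$-th quotient map with
probability $\lambda_i$ gives a lifting of width at most $\max_i |V(H_i)|$. A lifting also
remains valid if the edges of $H$ are changed in any way that decreases no cut.

\begin{theorem}\label{thm:main}
There are absolute constants $c,C>0$ such that for every $q \geq 2$ and every integer $k$
with $\log k \geq C q^2\log^2 q$ there is a graph $G$ with $k$ terminals and the following
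property. Every lifting for a cut sparsifier of $G$ of quality $q$ has width at least
\[
  2^{k^{c/(q^2 \log q)}}.
\]
In particular, a contraction of quality $q$ has at least this many vertices, and so does
some member of any convex combination of contractions of quality $q$.
\end{theorem}

For $q = \delta\sqrt{\log k}/\log\log k$ with a small constant $\delta$, the bound is
$2^{(\log k)^{\Omega(1/\delta^2)}}$. Hence contractions of quasipolynomial size cannot
guarantee quality $o(\sqrt{\log k}/\log\log k)$. This strengthens the theorem
of~\cite{CTY} in both size and quality.

Theorem~\ref{thm:main} does not settle the question for \emph{arbitrary} sparsifiers. For
example, the sparsifiers of quasi-bipartite graphs in~\cite{AGK,JLLS} discard most vertices
and scale up the remaining edges, and such graphs need not have a lifting.

Our first side result concerns upper bounds. It shows that a large constant quality does
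reduce the top exponent in the bound of~\cite{HKNR}. It also shows that improving
Theorem~\ref{thm:main} beyond $2^{k^{\Oh(1)}}$ would require a superpolynomial lower bound
for data structures.

\begin{theorem}\label{thm:upper}
\leavevmode
\begin{enumerate}
\item[(a)] For $3 \leq q \leq \sqrt{k}$, every graph with $k$ terminals has a contraction
of quality $q$ with $2^{2^{\Oh(k\log q/q^2)}}$ vertices.
\item[(b)] Let $\mathcal{G}$ be a class of graphs with $k$ terminals that is closed under
contraction. Suppose that each graph in $\mathcal{G}$ has an $s$-bit encoding from which
all its values $\mincut(S)$ can be estimated from above within a factor of $q$. Then each
graph in $\mathcal{G}$ has a contraction of quality $q$ with at most $k+2^{k(s+1)}$
vertices.
\end{enumerate}
\end{theorem}

The second side result concerns planar graphs. Krauthgamer and Rika~\cite{KR13,KR17} obtain
mimicking networks with $\Oh(k4^k)$ vertices by contracting edges, while~\cite{KPZ} gives a
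lower bound of $2^{k-2}$ edges for arbitrary mimicking networks. For edge contractions we
match the upper bound up to a constant factor.

\begin{theorem}\label{thm:planar}
For every $k \geq 5$ there is a planar graph with $k$ terminals and at least
$(k-2)4^{k-4}$ vertices such that no contraction that merges two adjacent vertices is a
mimicking network.
\end{theorem}

\paragraph{Related work.}
Quality $1+\eps$ can be achieved with near-linear size in planar graphs~\cite{CTcut} and in
quasi-bipartite graphs~\cite{JLLS}. When the terminals have degree one and the edges have
unit cost, there are mimicking networks of size $\Oh(k^3)$~\cite{KW}.

Chen and Tan~\cite{CTcut} observed that contraction-based cut sparsification is a
clustering problem in the hypercube, and our hard graph is a weighted hypercube too. The
idea behind our weights comes from Banach space theory. Figiel, Johnson, and
Schechtman~\cite{FJS} showed that a natural embedding of $\ell_2^n$ into $L_1$ factors well
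only through $L_1$-spaces of dimension exponential in $n$. Passing from a nonlinear map to
its average derivative is a classical device in Lipschitz extension~\cite{JL}, a subject
that was linked to sparsifiers in~\cite{MM}. Our proof does not invoke any of these
results.

\medskip
Sections~\ref{sec:main}, \ref{sec:upper}, and~\ref{sec:planar} contain the proofs of
Theorems~\ref{thm:main}, \ref{thm:upper}, and~\ref{thm:planar}, respectively.

\section{Exponential lower bound for constant quality}\label{sec:main}

We begin with an outline. Take a Gaussian point in $\R^n$ and measure it along $m$ almost
orthogonal directions, where $m$ is exponential in $n$. Add a little independent noise to
each measurement and record the signs. The non-terminals of $G$ are the possible sign
vectors, and the terminals are the possible rounded positions of the point. Each direction
defines a bipartition of the terminals with a cheap cut. We show that \emph{every} cheap
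cut for this bipartition is correlated with the noise of the corresponding measurement. A
sparsifier therefore has to remember something about each of $m$ independent random
variables, which takes $2^{\Omega(m)}$ vertices when $q$ is constant.

\paragraph{Parameters.}
Let
\[
  \eps = \frac{1}{400q}, \qquad
  n = \left\lfloor \frac{\ln k}{\ln(12/\eps)} \right\rfloor, \qquad
  m = \left\lfloor e^{\eps^2 n/4} \right\rfloor .
\]
Then $\eps^2 n = \Omega(\log k/(q^2\log q))$. Hence, if $C$ is large enough and $c$ is
small enough,
\begin{equation}\label{eq:par}
  e^{\eps^2 n/8} \geq \frac{16}{\eps^2}
  \qquad\text{and}\qquad
  e^{\eps^2 n/8} \geq k^{c/(q^2\log q)}.
\end{equation}
The first inequality implies $n \geq 1/\eps$.

Fix unit vectors $u_1,\ldots,u_m \in \R^n$ with $|\langle u_i,u_j\rangle| \leq \eps$ for
all $i \neq j$. To see that they exist, draw them independently and uniformly from
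$\{\pm n^{-1/2}\}^n$. By Hoeffding's inequality, the probability that some pair fails is at
most $\binom{m}{2}\cdot 2e^{-\eps^2 n/2} < 1$.

\paragraph{Vertices.}
The non-terminals of $G$ are the elements of $\{-1,1\}^m$. The terminals are the points of
\[
  Q_0 = \{ t \in \eps\mathbb{Z}^n : \|t\|_1 \leq 2n \}.
\]
The cubes of side $\eps$ centered at these points have disjoint interiors and lie in the
$\ell_1$-ball of radius $(2+\eps/2)n$. This ball has volume
$((4+\eps)n)^n/n! \leq 12^n$, so $|Q_0| \leq (12/\eps)^n \leq k$. We obtain $Q$ by adding
$k-|Q_0|$ isolated terminals to $Q_0$.

\paragraph{Edges.}
The costs come from the following random experiment. Let $X \in \R^n$ and $W \in \R^m$ be
independent standard Gaussian vectors, and put
\[
  Z_j = \langle X,u_j\rangle + \eps W_j, \qquad
  \sigma = (\sgn Z_1, \ldots, \sgn Z_m),
\]
where $\sgn 0 = 1$. The Gaussian vector $Z$ has covariance matrix
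$\Sigma = (\langle u_i,u_j\rangle)_{i,j} + \eps^2 I$. This matrix is positive definite, so
$Z$ has a density $\rho$ on $\R^m$. Note that every entry of $\Sigma - I$ has absolute
value at most $\eps$.

Next, round every coordinate of $X$ to one of the two neighboring multiples of $\eps$,
independently and without bias, using fresh randomness. Call the result $Y$. Let $T = Y$ if
$Y \in Q_0$, and $T = 0$ otherwise. Thus $\sigma$ is a random non-terminal and $T$ is a
random terminal. The graph $G$ has two kinds of edges.
\begin{itemize}
\item A \emph{terminal edge} joins each non-terminal $v$ to each $t \in Q_0$. Its cost is
$\eps^{-1}\Pr[\sigma = v,\ T = t]$.
\item A \emph{cube edge of direction $i$} joins any two non-terminals $v,v'$ that differ
only in coordinate $i$. Its cost $\omega(v,v')$ is the $(m-1)$-dimensional integral of
$\rho$ over the common facet of their orthants, that is, over
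$\{z : z_i = 0,\ v_\ell z_\ell > 0 \text{ for all } \ell \neq i\}$.
\end{itemize}
The construction is now complete. We will only consider the $m$ sets
\[
  S_j = \{ t \in Q_0 : \langle t,u_j\rangle \geq 0\}, \qquad j = 1,\ldots,m.
\]
We first check that they have cheap cuts. Let $\tau_j = \sgn\langle T,u_j\rangle$.

\begin{claim}\label{clm:cheap}
For every $j$ we have $\Pr[\sigma_j \neq \tau_j] \leq 3\eps$ and $\mincut_G(S_j) \leq 4$.
\end{claim}
\begin{proof}
The variable $\|X\|_1$ has mean at most $0.8n$ and variance at most $n$, and
$\|Y\|_1 \leq \|X\|_1 + \eps n$. By Chebyshev's inequality,
$\Pr[Y \notin Q_0] \leq 1/n \leq \eps$.

Let $b = \langle X,u_j\rangle$. If $T=Y$ and $\sigma_j \neq \tau_j$, then one of
$\eps W_j$ and $\langle Y-X,u_j\rangle$ has absolute value at least $|b|$. Conditioned on
$X$, these variables have second moments $\eps^2$ and at most $\eps^2/4$, respectively. So
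the conditional probability of this event is at most $\min(1,a^2/b^2)$, where
$a = \sqrt{5}\,\eps/2$. As $b$ is a standard Gaussian, its density is at most $0.4$, and
the unconditional probability is at most
\[
  0.4 \int_{\R} \min(1,a^2/b^2)\,db = 1.6\,a \leq 2\eps .
\]
This proves the first statement.

For the second, consider the cut $S_j \cup \{v : v_j = 1\}$. The terminal edges leaving it
cost $\eps^{-1}\Pr[\sigma_j \neq \tau_j] \leq 3$. The cube edges leaving it are those of
direction $j$. Their total cost is the density of $Z_j$ at zero, which is less than $1$.
\end{proof}

The cube edges were weighted so as to make Gaussian integration by parts exact. For a
function $F\colon \{-1,1\}^m \to \R$ define
\[
  D_iF = \sum \omega(v,v')\bigl(F(v)-F(v')\bigr),
\]
where the sum runs over the cube edges of direction $i$, with $v_i = 1$ and $v'_i=-1$.

\begin{claim}\label{clm:stein}
For every $F$ and every $j$,
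\[
  \E[Z_jF(\sigma)] = \sum_{i=1}^m \Sigma_{ij}\, D_iF
  \qquad\text{and}\qquad
  \E[W_jF(\sigma)] = \eps\, D_jF .
\]
\end{claim}
\begin{proof}
Let $L$ be a linear function of $(X,W)$ and let $a_i = \Cov(L,Z_i)$. The variables are
jointly Gaussian and centered, so $\E[L \mid Z] = \langle a,\Sigma^{-1}Z\rangle$. Since
$\nabla\rho(z) = -\rho(z)\Sigma^{-1}z$, we get
\[
  \E[L\,F(\sigma)] = -\sum_{i=1}^m a_i \int_{\R^m} F(\sgn z)\,\partial_i\rho(z)\,dz .
\]
In the $i$-th term, integrate over $z_i$ first. The function $F(\sgn z)$ is constant on
each of the two half-lines. The integral of $\partial_i\rho$ equals $-\rho|_{z_i=0}$ over
the positive half-line and $\rho|_{z_i=0}$ over the negative one. Integrating over the
other coordinates, we see that the $i$-th integral is $-D_iF$. Hence
$\E[L\,F(\sigma)] = \sum_i a_i D_iF$. It remains to take $L=Z_j$ and $L=W_j$.
\end{proof}

The next lemma is the key step. The terminal edges force a cheap cut to be correlated with
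$Z_j$. By almost orthogonality, the directions other than $j$ contribute little to this
correlation. Thus $D_jF$ is large, and this quantity measures the correlation with $W_j$.

\begin{lemma}\label{lem:noise}
Let $A$ be an $S_j$-separating cut in $G$, and let $F(v)=1$ for $v \in A$ and $F(v)=-1$
otherwise. Then
\[
  \E[W_jF(\sigma)] \geq \eps\left(\tfrac23 - 24\eps - 10\eps\cdot\cut_G(A)\right).
\]
\end{lemma}
\begin{proof}
Let $\kappa = \cut_G(A)$. The terminal edges leaving $A$ cost
$\eps^{-1}\Pr[F(\sigma) \neq \tau_j]$, so this probability is at most $\eps\kappa$. By
Claim~\ref{clm:cheap}, the event $\mathcal{E} = \{F(\sigma) \neq \sigma_j\}$ has
probability at most $\eps(\kappa+3)$. Using $2|z| \leq z^2/8+8$, we obtain
\[
  \E[Z_jF(\sigma)] = \E|Z_j| - 2\,\E\bigl[|Z_j|\one_{\mathcal{E}}\bigr]
  \geq \sqrt{2/\pi} - \frac{1+\eps^2}{8} - 8\Pr[\mathcal{E}]
  \geq \frac23 - 8\eps(\kappa+3).
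\]
On the other hand, the cube edges leaving $A$ cost at most $\kappa$, so
$\sum_i |D_iF| \leq 2\kappa$. The first identity of Claim~\ref{clm:stein} and the bound on
the entries of $\Sigma-I$ give
\[
  \E[Z_jF(\sigma)] \leq D_jF + \eps\sum_{i=1}^m |D_iF| \leq D_jF + 2\eps\kappa .
\]
Together, the two inequalities yield $D_jF \geq \frac23 - 24\eps - 10\eps\kappa$. The lemma
now follows from the second identity of Claim~\ref{clm:stein}.
\end{proof}

\begin{lemma}\label{lem:width}
Let $H$ be a graph with $\mincut_H(S_j) \leq q\cdot\mincut_G(S_j)$ for all $j$, and let
$\pi$ be a lifting for $H$ of width $N$. Then $\ln N \geq \eps^2 m/8$.
\end{lemma}
\begin{proof}
Let $B_j$ be a minimum $S_j$-separating cut in $H$. The \emph{signature} of a vertex
$h \in V(H)$ is the vector $\chi(h) \in \{-1,1\}^m$ with $\chi_j(h)=1$ if and only if
$h \in B_j$. Draw $\pi$ independently of the experiment that defines $G$.

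Since $\pi$ fixes the terminals, $\pi^{-1}(B_j)$ is always an $S_j$-separating cut in $G$.
By Claim~\ref{clm:cheap}, its expected cost is at most $\cut_H(B_j) \leq 4q$. We apply
Lemma~\ref{lem:noise} for every outcome of $\pi$ and take the average:
\[
  \E\bigl[W_j\,\chi_j(\pi(\sigma))\bigr]
  \geq \eps\left(\tfrac23 - 24\eps - 40q\eps\right) \geq \frac{\eps}{2}.
\]
Summing over $j$ gives $\E\langle W,\chi(\pi(\sigma))\rangle \geq \eps m/2$.

Now fix an outcome of $\pi$, and let $R$ be the maximum of $\langle W,\chi(h)\rangle$ over
the at most $N$ vertices $h$ in its image. Each of these inner products is a centered
Gaussian of variance $m$. By Jensen's inequality,
$e^{\lambda\E R} \leq \E e^{\lambda R} \leq Ne^{\lambda^2m/2}$ for every $\lambda>0$.
Optimizing over $\lambda$ gives $\E R \leq \sqrt{2m\ln N}$. Since
$\langle W,\chi(\pi(\sigma))\rangle \leq R$, we conclude that
$\eps m/2 \leq \sqrt{2m\ln N}$, as required.
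\end{proof}

By Lemma~\ref{lem:width} and~\eqref{eq:par}, the width $N$ of a lifting for any sparsifier
of quality $q$ satisfies
\[
  \ln N \geq \frac{\eps^2}{16}\,e^{\eps^2n/4} \geq e^{\eps^2n/8} \geq k^{c/(q^2\log q)} .
\]
Theorem~\ref{thm:main} follows. Since $G$ has $2^m$ non-terminals, for constant $q$ the
bound of Lemma~\ref{lem:width} is optimal for this graph up to a constant factor in the
exponent.

\section{Upper bounds from short encodings}\label{sec:upper}

The argument of~\cite{HKNR} preserves any $r$ chosen cuts exactly, using $2^r$
non-terminals. Here we show that if there are few possible approximate behaviors, then a
few well-chosen cuts control all the others. The proof is an instance of Occam's razor from
learning theory~\cite{BEHW}.

Fix a graph $G$. We say that a family $\mathcal{P}$ of subsets of $Q$ \emph{describes} a
contraction $H$ of $G$ if
\[
  \{S : \mincut_H(S) = \mincut_G(S)\} \subseteq \mathcal{P} \subseteq
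  \{S : \mincut_H(S) \leq q\cdot\mincut_G(S)\}.
\]

\begin{lemma}\label{lem:occam}
Suppose that there is a list of at most $2^s$ families, for an integer $s$, such that every
contraction of $G$ is described by one of them. Then $G$ has a contraction of quality $q$
with at most $k+2^{k(s+1)}$ vertices.
\end{lemma}
\begin{proof}
Fix a minimum $S$-separating cut $A_S$ of $G$ for every $S$. For a family $\mathcal{F}$ of
subsets of $Q$, let $H_{\mathcal{F}}$ be obtained by merging the non-terminals that are not
separated by any $A_S$ with $S\in\mathcal{F}$. This graph has at most
$k+2^{|\mathcal{F}|}$ vertices and preserves $\mincut(S)$ for every $S \in \mathcal{F}$.
Call $S$ \emph{bad} if $\mincut_{H_{\mathcal{F}}}(S) > q\cdot\mincut_G(S)$. Enlarging
$\mathcal{F}$ refines the partition, so it creates no new bad sets.

Start with $\mathcal{F}=\emptyset$, and let $\mathcal{B}\neq\emptyset$ be the current
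family of bad sets. Call a listed family \emph{small} if it contains at most half of
$\mathcal{B}$. Draw $s+1$ independent uniform elements of $\mathcal{B}$. A fixed small
family contains all of them with probability at most $2^{-s-1}$. Hence some sample is
contained in no small family, and we add such a sample to $\mathcal{F}$.

A listed family that describes the new graph $H_{\mathcal{F}}$ contains the sample, so it
is not small. None of its members is bad any longer. Thus the number of bad sets has
dropped by more than half. After at most $k$ rounds no bad set remains, and
$|\mathcal{F}| \leq k(s+1)$.
\end{proof}

Part~(b) of Theorem~\ref{thm:upper} is immediate. If the encoding of a contraction $H$
gives estimates $g(S)$ with $\mincut_H(S) \leq g(S) \leq q\cdot\mincut_H(S)$, then the
family $\{S : g(S) \leq q\cdot\mincut_G(S)\}$ describes $H$. There are at most $2^s$ such
families.

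For part~(a) we use a theorem of Barvinok~\cite{Barvinok}: for every norm on a real space
of dimension $d$ and every odd $r \geq 1$, there is a nonnegative polynomial $p$ of degree
$2r$ such that
\[
  p(x)^{1/(2r)} \leq \|x\| \leq \binom{d+r-1}{r}^{1/(2r)} p(x)^{1/(2r)}
  \qquad\text{for all } x.
\]
By passing to a quotient, the same holds for seminorms. Given a contraction $H$ and
$x \in \R^Q$, let $\|x\|_H$ be the minimum of $\sum_{uv}\mathrm{cost}(uv)\,|y_u-y_v|$ over
all extensions $y \in \R^{V(H)}$ of $x$. This is a seminorm, and rounding $y$ at a random
threshold shows that $\|\one_S\|_H = \mincut_H(S)$.

Let $r$ be the least odd integer with $r \geq 6k/q^2$. For $3 \leq q \leq \sqrt{k}$ we have
$r \leq 8k/q^2$, and the approximation factor above is at most $\sqrt{e(1+k/r)} \leq q$.
Therefore, if $p$ is the polynomial for $\|\cdot\|_H$, the family
\[
  \{S : p(\one_S) \leq \mincut_G(S)^{2r}\}
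\]
describes $H$. The coefficient vector of $p$ lies in a space of dimension
$D = \binom{k+2r}{2r} = 2^{\Oh(k\log q/q^2)}$, and the family records which of $2^k$ fixed
closed halfspaces contain this vector. By the standard bound for hyperplane arrangements,
there are at most $(2^k+1)^D$ such families. We apply Lemma~\ref{lem:occam} with
$s=(k+1)D$. Since $k\log q/q^2 = \Omega(\log k)$ in the given range of $q$, part~(a)
follows.

\section{A tight planar example}\label{sec:planar}

To prove Theorem~\ref{thm:planar}, we construct a planar graph in which every edge belongs
to the unique minimum $S$-separating cut for some $S$. As in~\cite{KPZ}, we describe the
dual graph and place the terminals at two poles and along an equator. The difference is
that our cycles share no edges and cross each other as often as their topology forces them
to.

Let $d=k-2$. Puncture the sphere at the poles $p_n,p_s$ and at points $p_1,\ldots,p_d$ of
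the equator, indexed cyclically. The \emph{meridian} through $p_\ell$ consists of an arc
$\alpha_\ell^0$ from $p_n$ to $p_\ell$ and an arc $\alpha_\ell^1$ from $p_\ell$ to $p_s$.
The meridians divide the sphere into $d$ disks, which we call \emph{lunes}. For every
non-constant $w \in \{0,1\}^d$, let $S_w = \{p_n\}\cup\{p_\ell : w_\ell=1\}$. Consider a
simple closed curve that goes once around the sphere and crosses the $\ell$-th meridian
only once, in the arc $\alpha_\ell^{w_\ell}$. It separates $S_w$ from the other punctures
and has at least two punctures on each side.

Equip the punctured sphere with a complete hyperbolic metric of finite area in which the
arcs are geodesics. We use the following standard facts, see~\cite[Chapter~1]{FM}. A simple
closed curve that is not homotopic to a point or a puncture is freely homotopic to a unique
closed geodesic. This geodesic is simple, it is the unique shortest curve in its homotopy
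class, and it crosses each of the geodesic arcs the least possible number of times. Let
$\gamma_w$ be the geodesic obtained for $w$. It still crosses every meridian exactly once,
in the prescribed arc. The geodesics $\gamma_w$ are distinct, so they meet transversally in
finitely many points and form a plane graph $\Gamma_0$. We move the meridians slightly so
that they avoid the vertices of $\Gamma_0$.

More than two geodesics may pass through a vertex. To separate such crossings, remove a
small disk around every vertex and identify it with a Euclidean unit disk. Reconnect the
two ends of each geodesic by a straight chord, moving the ends slightly so that no three
chords are concurrent. Any two chords of one disk cross. Call the resulting plane graph
$\Gamma$, and let $\cycle_w$ be the cycle that replaces $\gamma_w$. The cycles $\cycle_w$
partition the edges of $\Gamma$, and every vertex has degree $2$ or $4$.

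We now assign costs. Choose $\delta>0$ such that, for every $w$, every closed walk in
$\Gamma_0$ other than $\gamma_w$ that repeats no edge and is homotopic to $\gamma_w$ is
longer than $\gamma_w$ by at least $\delta$. This is possible because there are finitely
many such walks. The edges inside the disks get costs proportional to their Euclidean
lengths, with a total less than $\delta$. Every other edge gets the hyperbolic length of
the corresponding edge of $\Gamma_0$, plus $M$ for each crossing with a meridian. Here $M$
exceeds the total length of $\Gamma_0$ plus $\delta$.

Let $G$ be the dual of $\Gamma$, with the faces that contain punctures as terminals. These
are $k$ distinct faces, as any two punctures are separated by some $\cycle_w$.

\begin{lemma}\label{lem:unique}
For every non-constant $w$, the minimum $S_w$-separating cut in $G$ is unique, and its
edges are dual to those of $\cycle_w$.
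\end{lemma}
\begin{proof}
Let $K$ be the subgraph of $\Gamma$ dual to a minimum $S_w$-separating cut. All its degrees
are even, and its cost is at most that of $\cycle_w$, which is less than $(d+1)M$. The ends
of $\alpha_\ell^{w_\ell}$ lie on different sides of the cut, so $K$ crosses each of these
$d$ arcs. Consequently, it crosses each of them once and has no other crossing with a
meridian.

Inside each lune, $K$ has exactly two loose ends, and by parity it contains a path between
them. These paths form a cycle $K' \subseteq K$. As the lunes are disks without punctures,
$K'$ is homotopic to $\cycle_w$. Shrinking the small disks to points turns $K'$ into a
closed walk in $\Gamma_0$ that repeats no edge. This walk must be $\gamma_w$, for otherwise
$K'$ would cost more than $\cycle_w$ by the choice of $\delta$. Hence $K'$ and $\cycle_w$
agree outside the small disks. Inside each of them, a chord is the unique shortest path
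between its ends, so $K'=\cycle_w$. All costs are positive, and therefore $K=\cycle_w$.
\end{proof}

Every edge of $G$ is dual to an edge of some $\cycle_w$. By Lemma~\ref{lem:unique}, a
contraction that merges its endpoints strictly increases $\mincut(S_w)$.

It remains to count the vertices. If $(w_\ell,w_{\ell+1}) = (0,1)$ and
$(w'_\ell,w'_{\ell+1}) = (1,0)$, then the ends of $\cycle_w$ and $\cycle_{w'}$ alternate on
the boundary of the lune between the meridians $\ell$ and $\ell+1$. So the two cycles cross
inside that lune. There are $4^{d-2}$ such pairs for each lune, and thus $\Gamma$ has at
least $d\,4^{d-2}$ vertices of degree $4$. By Euler's formula,
\[
  |V(G)| \geq |E(\Gamma)| - |V(\Gamma)| + 2 \geq d\,4^{d-2} = (k-2)\,4^{k-4},
\]
which proves Theorem~\ref{thm:planar}.

\end{document}
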